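\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}[thm]{Question}
\newtheorem{defin}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{hyp}[thm]{Hypothesis}

\newcommand{\K}{\mathbf{K}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\Mon}{\mathfrak{C}}
\newcommand{\Ll}{\mathbb{L}}
\newcommand{\LS}{\operatorname{LS}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Hull}{\operatorname{H}}
\newcommand{\Sep}{\operatorname{Sep}}
\newcommand{\Uq}{\operatorname{U}}
\newcommand{\seq}[1]{\langle #1 \rangle}
\newcommand{\rest}{\upharpoonright}
\newcommand{\ind}[1]{\mathrel{\downarrow_{#1}}}
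\newcommand{\ba}{\bar{a}}
\newcommand{\bb}{\bar{b}}
\newcommand{\bz}{\bar{z}}

\title{On categoricity in infinitely many successive cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{abstract elementary classes, categoricity, amalgamation, pregeometries, weak diamond}

\begin{document}

\begin{abstract}
Let $\K$ be an abstract elementary class with arbitrarily large models and let $\lambda \ge \LS(\K)$. We prove in ZFC that if $\K$ is categorical in $\lambda^{+n}$ for every $n<\omega$ and has amalgamation in the single cardinal $\lambda$, then $\K$ is categorical in every cardinal above $\lambda$. Without any amalgamation, the same conclusion follows from categoricity throughout $[\lambda,(2^\lambda)^{+\omega})$. This answers a question of Vasey for all classes with arbitrarily large models. We assume no tameness, no large cardinals, and no cardinal arithmetic.
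\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

By Morley's theorem, a countable first-order theory which is categorical in $\aleph_1$ is categorical in all uncountable cardinals. For infinitary logics one small cardinal says much less about the large ones, but Shelah \cite{sh87} discovered that infinitely many small cardinals can be enough:

\begin{fact}\label{shelah-fact}
Suppose that $2^{\aleph_n}<2^{\aleph_{n+1}}$ for each $n<\omega$. Then a sentence of $\Ll_{\omega_1,\omega}$ which is categorical in all the $\aleph_n$ is categorical in all infinite cardinals.
\end{fact}

Shelah and Vasey \cite{multidim} extended the method to abstract elementary classes (AECs). In both works one shows that independent $n$-dimensional diagrams of models amalgamate uniquely. Each increase of $n$ consumes a further instance of the weak diamond \cite{dvsh}, which is why infinitely many inequalities are assumed. Two examples limit what can be hoped for in ZFC.

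\begin{example}\label{examples} \
\begin{enumerate}
\item For each $k<\omega$ there is a sentence of $\Ll_{\omega_1,\omega}$, with amalgamation and arbitrarily large models, which is categorical in $\aleph_0,\ldots,\aleph_k$ but not in all larger cardinals \cite{hs,bk}.
\item Under Martin's axiom there is an AEC which is categorical in all infinite cardinals below the continuum and has no model larger than the continuum \cite[\S I.6]{shbook}. It fails amalgamation. The continuum may exceed $\aleph_\omega$ here.
\end{enumerate}
\end{example}

In view of the second example, Vasey \cite[Question 1.9]{vasey} proposed to pay for the missing cardinal arithmetic with a longer interval:

\begin{question}\label{vasey-q}
Let $\K$ be an AEC and $\lambda=\LS(\K)$. Does categoricity in all cardinals of $[\lambda,\beth_\omega(\lambda))$ imply categoricity in all cardinals above $\lambda$?
\end{question}

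He answered this positively for tame AECs with weak amalgamation and coherent sequences \cite[Corollary 5.9]{vasey}. Tameness is also the hypothesis behind the upward transfer of Grossberg and VanDieren \cite{gv}. It rules out exactly the higher-dimensional behavior seen in Example \ref{examples}(1). For arbitrary AECs, a recent preprint of OpenAI \cite{openai} proves the eventual categoricity conjecture in ZFC. That argument starts from a proper class of categoricity cardinals, so it does not apply to a short interval above $\LS(\K)$.

In this paper we prove the following, in ZFC.

\begin{enumerate}
\item For classes with arbitrarily large models, all the cardinal arithmetic in Fact \ref{shelah-fact} can be replaced by one instance of amalgamation: \\

\textbf{Theorem \ref{main-thm}.} Let $\K$ be an AEC with arbitrarily large models and let $\lambda\ge\LS(\K)$. If $\K$ has amalgamation in $\lambda$ and is categorical in $\lambda^{+n}$ for all $n<\omega$, then $\K$ is categorical in every cardinal $\ge\lambda$. \\

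By Example \ref{examples}(1), no fixed finite number of successors would suffice.

\item One instance of amalgamation is always available below $2^\lambda$, and so: \\

\textbf{Corollary \ref{main-cor}.} Let $\K$ be an AEC with arbitrarily large models and let $\lambda\ge\LS(\K)$. If $\K$ is categorical in every cardinal of $[\lambda,(2^\lambda)^{+\omega})$, then $\K$ is categorical in every cardinal $\ge\lambda$. If $2^\lambda<2^{\lambda^+}$, the interval $[\lambda,\lambda^{+\omega})$ is enough. \\
\end{enumerate}

Since $(2^\lambda)^{+\omega}\le\beth_\omega(\lambda)$, a class as in Question \ref{vasey-q} is categorical in all larger cardinals if and only if it has arbitrarily large models. We do not know whether it must have them (Vasey proves this under his additional hypotheses). That existence problem is what remains open of the question.

The proof replaces the weak diamond by geometry. We show that a class with a suitable invariant pregeometry, categorical in $\omega$ successive cardinals, has amalgamation (Theorem \ref{ap-thm}). The key is that the union of two independent models can be completed to a model without creating new dependence (Theorem \ref{hull-thm}). Conversely, amalgamation in one cardinal produces such a pregeometry (Theorem \ref{geometry-thm}). We deduce that an extension of full dimension is determined by a basis (Theorem \ref{unique-thm}). This says that a second AEC $\D$, whose objects are models together with two based extensions, is again categorical in $\omega$ successive cardinals. The class $\D$ carries an obvious pregeometry, so it has amalgamation and satisfies the hypotheses we started with. Categoricity of $\D$ below a cardinal gives categoricity of $\K$ in that cardinal, and we conclude by an induction over all such classes at once.

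Several ingredients are borrowed. The simultaneous induction goes back to \cite{sh87}, and classification by the geometry of a minimal type goes back to Baldwin and Lachlan \cite{bl}. Versions of both are used in \cite{openai}. Comparison of two chains in a successor cardinal, minimal types and reduced triples are tools of \cite{sh576}. Our final extensions are modeled on the weak amalgamation property of Ivanov and Kechris--Rosendal \cite{ivanov,kr}, which is unrelated to the property of that name in \cite{vasey}. The claim inside Lemma \ref{parallel-exists} adapts the local character argument of \cite[Lemma 4.6]{vasey}. That a pregeometry can make higher amalgamation automatic was shown for quasiminimal classes in \cite{bhhkk}. There, unlike here, a model is the closure of a basis.

The reader should know the basics of AECs, as in \cite{baldwin}. Good frames are not used.

\section{Preliminaries}

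\subsection{Conventions}

We write $M\le N$ for the ordering of $\K$, and $M<N$ if also $M\ne N$. The class of models of cardinality $\kappa$ is $\K_\kappa$. Embeddings are $\K$-embeddings, and a map is \emph{over $A$} if it fixes $A$ pointwise. We write $AB$ for $A\cup B$. Chains are increasing and continuous. A \emph{pair} in $\K_\kappa$ is $(M,N)$ with $M\le N$ both in $\K_\kappa$, and it is \emph{proper} if $M<N$. For such a pair, $N$ is \emph{universal} over $M$ if every extension of $M$ in $\K_\kappa$ embeds into $N$ over $M$. Types are Galois types. The following is assumed until Theorem \ref{main-thm}.

\begin{hyp}\label{hyp}
$\K$ is an AEC with arbitrarily large models, $\LS(\K)\le\lambda$, all models of $\K$ have cardinality at least $\lambda$, and $\K$ is categorical in $\lambda^{+n}$ for all $n<\omega$.
\end{hyp}

A set is \emph{small} if its cardinality is less than $\lambda^{+\omega}$. Before Section \ref{main-sec}, the letters $\kappa,\theta,\nu$ denote cardinals of the form $\lambda^{+n}$. A \emph{large} model is one of cardinality $\lambda^{+\omega}$, and $\Mon,\Mon'$ always denote large models. By categoricity, every small model has a large extension. We do not assume that large models are homogeneous.

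\subsection{Ehrenfeucht--Mostowski models}

\begin{fact}[see \cite{baldwin}]
There is a functor $E$ from linear orders of cardinality at least $\lambda$ to $\K$, with $\|E(J)\|=|J|$, and a set of $\lambda$ terms, such that each element of $E(J)$ is $\tau(s)$ for a term $\tau$ and a finite increasing sequence $s$ from $J$ (a \emph{support} of the element). An order embedding $e$ induces the embedding $\hat e:\tau(s)\mapsto\tau(e(s))$. Inclusions induce inclusions.
\end{fact}

When working in $\K_\kappa$, we let $I$ be the lexicographically ordered set of finitely supported functions from $\omega$ to $\kappa^*+\{0\}+\kappa$. We write $I\times\alpha$ for the sum of $\alpha$ copies of $I$. The order $I$ has no endpoints, each nonempty open interval of $I$ contains a copy of $I$, and $I\times\kappa$ embeds into $I$. By induction on $\alpha$ it follows that
\begin{equation}\label{absorb}
\text{for $\alpha<\kappa^+$, the order $I\times\alpha$ embeds into every nonempty open interval of $I$.}
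\end{equation}

\begin{lem}\label{two-chains}
Let $(M,N)$ be a pair in $\K_\kappa$.
\begin{enumerate}
\item If $(L,L')$ is a proper pair in $\K_\kappa$, there is a chain $\seq{L_i:i\le\beta}$ in $\K_\kappa$, $\beta>0$, such that $L_0=M$, $N\le L_\beta$, and each $(L_i,L_{i+1})$ is isomorphic to $(L,L')$.
\item If $\sigma\le\kappa$ is an infinite regular cardinal, there are $\delta<\beta<\kappa^+$, with $\delta$ of cofinality $\sigma$, and an embedding of $N$ into $E(I\times\beta)$ taking $M$ onto $E(I\times\delta)$.
\end{enumerate}
\end{lem}
\begin{proof}
Enlarging $N$, assume $M<N$. By categoricity in $\kappa$ there is a chain $\seq{M_\alpha:\alpha<\kappa^+}$ with all steps isomorphic to $(M,N)$. For (1), take a second chain $\seq{L_\alpha:\alpha<\kappa^+}$ with all steps isomorphic to $(L,L')$. For (2), take $L_\alpha=E(I\times(1+\alpha))$. By categoricity in $\kappa^+$ we may assume that the two chains have the same union. For club many $\delta$ we then have $M_\delta=L_\delta$, and $M_{\delta+1}\le L_\beta$ for some $\beta$.
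\end{proof}

\subsection{Final extensions and elementary maps}

\begin{defin}
Let $(M,N)$ be a pair in $\K_\kappa$. We call $N$ \emph{final over $M$} if every extension of $N$ in $\K_\kappa$ embeds into $N$ over $M$.
\end{defin}

Final extensions are proper, since $\K_\kappa$ has no maximal models.

\begin{lem}\label{final} \
\begin{enumerate}
\item If $M\le M'$ and $\|M\|=\kappa<\|M'\|$, then some $N\le M'$ is final over $M$.
\item If $N$ is final over $M\in\K_\kappa$ and $(M_0,N_0)$ is a pair in $\K_\kappa$, then some embedding of $N_0$ into $N$ takes $M_0$ onto $M$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) We may assume $\|M'\|=\kappa^+$. By bookkeeping, build a strictly increasing chain $\seq{M_\gamma:\gamma<\kappa^+}$ in $\K_\kappa$ such that for all $\alpha<\beta<\kappa^+$ there is $\gamma\ge\beta$ with the following property: if some extension of $M_\gamma$ in $\K_\kappa$ does not embed into $M_\beta$ over $M_\alpha$, then neither does $M_{\gamma+1}$. By categoricity, assume that the union is $M'$. Fix $\alpha$ with $M\le M_\alpha$. Since $M'\cong E(I\times\kappa^+)$, \eqref{absorb} gives $\beta>\alpha$ such that every $M_\gamma$ with $\gamma\ge\beta$ embeds into $M_\beta$ over $M_\alpha$. For the $\gamma$ associated with $\alpha$ and $\beta$, the model $M_\gamma$ is final over $M$.

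(2) Apply Lemma \ref{two-chains}(1) to $(M_0,N_0)$, with steps isomorphic to $(M,N)$. The resulting $L_\beta$ embeds into $L_1$ over $L_0$.
\end{proof}

\begin{defin}
A map $f$ from a small set $A\subseteq\Mon$ to $\Mon'$ is \emph{elementary} if it extends to an embedding $N\to\Mon'$ whenever $A\subseteq N\le\Mon$ and $\|N\|=|A|+\lambda$. For tuples, possibly infinite, $\ba\equiv_C\bb$ means that there is an elementary map over $C$ sending $\ba$ to $\bb$.
\end{defin}

\begin{lem}\label{elem} \
\begin{enumerate}
\item If $N\le\Mon$ is final over $M$ and $f:N\to\Mon'$ is an embedding, then $f\rest M$ is elementary.
\item Restrictions, inverses and compositions of elementary maps are elementary. An elementary map on $A$ has an elementary extension to any superset of cardinality at most $|A|+\lambda$.
\item (Saturation) If $A\subseteq M'\le\Mon$ and $|A\bb|+\lambda<\|M'\|$, there is $\bb'$ in $M'$ with $\bb'\equiv_A\bb$.
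\item If $\K_\kappa$ has amalgamation, then final extensions in $\K_\kappa$ are the same as universal ones, embeddings of models of cardinality $\kappa$ are elementary, and an isomorphism between submodels of cardinality $\kappa$ of two models in $\K_{\kappa^+}$ extends to an isomorphism of these two models.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), embed any larger submodel of the same cardinality into $N$ over $M$ and compose with $f$. In (2), restriction is clear. For the rest, extend the map to a model $N$ which is final over a model $M$ containing the relevant sets, and apply (1) to the extension and to its inverse. For (3), take $M\le N\le M'$ of cardinality $|A\bb|+\lambda$ with $A\subseteq M$ and $N$ final over $M$. Take a model which is final over some model containing $N\bb$, embed it into $N$ over $M$, and use (1). The first assertion of (4) is immediate. The others follow from it by Lemma \ref{final}(1) and back and forth.
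\end{proof}

Suppose that $\K_\lambda$ has amalgamation, and let $\sigma\le\lambda$ be an infinite regular cardinal. A \emph{$\sigma$-limit over $M$} is the union of a chain $\seq{M_i:i<\sigma}$ in $\K_\lambda$ with $M_0=M$ and each $M_{i+1}$ universal over $M_i$. By \eqref{absorb}, $\seq{E(I\times(1+i)):i<\sigma}$ is such a chain. The usual back and forth argument (see \cite{baldwin}) and Lemma \ref{elem}(4) give:

\begin{fact}\label{limit}
Suppose that $\K_\lambda$ has amalgamation. Any two $\sigma$-limits over $M$ are isomorphic over $M$. If $\seq{M_i:i<\sigma}$ is a chain as above inside $M'\in\K_{\lambda^+}$, then $M'$ can be identified with $E(I\times\lambda^+)$ so that the union of the chain is $E(I\times\sigma)$ and each $E(I\times i)$, $0<i<\sigma$, is contained in some $M_j$.
\end{fact}

\section{Geometries and hulls}

A pregeometry will typically be defined over a submodel. We cannot add constants for this submodel, because without amalgamation that might destroy categoricity. We use instead a family of pregeometries which all give the same notion of independence.

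\begin{defin}
A \emph{chart} consists of a model $M_*\in\K_\lambda$, its \emph{base}, and for each $N\ge M_*$ a pregeometry $(P(N),\cl)$ with $P(N)\subseteq N$. We require that any embedding $f:N\to N'$ over $M_*$ maps $P(N)$ isomorphically onto $P(N')\cap f[N]$, and that this set is closed in $P(N')$.
\end{defin}

Elements of $P(N)$ are called \emph{points}. For $A,B,C\subseteq N$, we write $A\ind{C}B$ if each finite set of points of $A$ has the same dimension over the points of $BC$ as over the points of $C$. Likewise closures, independent sets, bases and $\dim(N/M)$ refer to the points of the sets involved. We use symmetry, monotonicity, transitivity and finite character of $\downarrow$ without comment. An example is the \emph{trivial chart} with a given base, in which $P(N)=N$ and every set is closed.

\begin{defin}
Two charts with bases contained in $M$ \emph{agree over $M$} if for every small $N\ge M$ they give the same value to $\dim(N/M)$, and the same meaning to $A\ind{C}B$ whenever $A,B,C$ are nonempty unions of models between $M$ and $N$. A \emph{geometry} on $\K$ is a nonempty class of charts, closed under isomorphism, any two of which agree over every small model of cardinality greater than $\lambda$ containing their bases.
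\end{defin}

Given a geometry, it makes sense to call a pair $(M,N)$ in $\K_\kappa$, $\kappa>\lambda$, \emph{one-dimensional} if $\dim(N/M)=1$. This property is preserved by all isomorphisms.

For the rest of this section we fix a chart. Unless we say otherwise, models extend $M_*$ and maps are over $M_*$.

\begin{defin}
A small model $M$ is \emph{admissible} if either $\|M\|>\lambda$, or $\K_\lambda$ has amalgamation and $M$ is a $\sigma$-limit over $M_*$ for some $\sigma$.
\end{defin}

\begin{lem}[Extension]\label{ext}
If $M\le\Mon$ is admissible, $A,Z\subseteq\Mon$, $|A|\le\|M\|$ and $Z$ is small, then there is an elementary $g:MA\to\Mon$ over $M$ with $g[A]\ind{M}Z$.
\end{lem}
\begin{proof}
Let $\kappa=\|M\|$, and first suppose $|Z|\le\kappa$. Take $F\le F'\le\Mon$ in $\K_\kappa$ with $MAZ\subseteq F$ and $F'$ final over $F$. We can identify $F'$ with a submodel of some $E(I\times\beta)$, $\beta<\kappa^+$, so that $M=E(I\times\delta)$, $\delta$ is a limit, and $M_*\subseteq E(I\times\gamma)$ for some $\gamma<\delta$. For $\kappa>\lambda$ use Lemma \ref{two-chains}(2) with $\sigma=\lambda^+$, and for $\kappa=\lambda$ use Fact \ref{limit}.

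Put $M'=E(I\times(\delta\cup[\beta,\kappa^+)))$. Given a finite tuple of $M'$, \eqref{absorb} provides an order embedding $e$ such that $\hat e$ fixes this tuple and $M_*$, and maps $E(I\times\beta)$ into $M$. Hence $M'\ind{M}F$. In a large extension $\Mon'$ of $E(I\times\kappa^+)$, saturation gives a copy of $A$ over $M$ inside $M'$. Since $\id_F$ is elementary between $\Mon'$ and $\Mon$, we can carry this copy back to $\Mon$ over $F$.

In general, take $\nu\ge\kappa+|Z|$ and identify a submodel of $\Mon$ of cardinality $\nu^+$ containing $MAZ$ with $E(\nu^+)$. Say $MAZ\subseteq E(\beta)$, $\beta<\nu^+$. Closing off in $\omega$ steps, find $J\subseteq\beta$ of cardinality $\kappa$ with $MA\subseteq E(J)$ and $E(J\cup[\beta,\beta+\omega))\ind{E(J)}E(\beta)$. By indiscernibility, $E(J\cup[\beta,\nu^+))\ind{E(J)}E(\beta)$. By the first case there is a copy $A'$ of $A$ over $M$ with $A'\ind{M}E(J)$. Saturation gives a copy of $A'$ over $E(J)$ inside $E(J\cup[\beta,\nu^+))$, and this is as required.
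\end{proof}

We refer to an application of this lemma as \emph{moving $A$ over $M$}.

\begin{remark}\label{tacit}
An admissible $C\le\Mon$ thus has an admissible final extension in $\Mon$ which is independent from $Z$ over $C$. When we build a chain of admissible models of cardinality $\lambda$, we tacitly enlarge each successor model in this way. This preserves the independence conditions and makes the unions at limit stages admissible. Iterating along such a chain, $C$ has extensions of every larger small cardinality which are independent from $Z$ over $C$.
\end{remark}

A model containing $AB$ may contain points outside the closure of $AB$. The next definition asks that these points can be kept out of the way.

\begin{defin}
An \emph{independent triple} $(M;A,B)$ in $\Mon$ consists of small submodels with $M\le A$, $M\le B$ and $A\ind{M}B$. It \emph{has hulls} if for every small $Z\subseteq\Mon$ there is an admissible $C\le\Mon$ of cardinality $\|A\|+\|B\|$ such that $AB\subseteq C$ and $C\ind{AB}Z$.

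A pair $(M,A)$ in $\K_\theta$ is \emph{good} if in every large $\Mon\ge A$, every independent triple $(M;A,B)$ with $B\in\K_\theta$ admissible has hulls. We write $\Hull(\theta)$ if every pair of admissible models in $\K_\theta$ is good.
\end{defin}

\begin{lem}\label{compose}
Let $\seq{A_i:i\le\beta}$ be a chain and let $(A_0;A_\beta,B)$ be an independent triple in $\Mon$, with $B$ admissible. Suppose that every independent triple $(A_i;A_{i+1},C)$ in $\Mon$, with $C$ admissible of cardinality $\|A_i\|+\|B\|$, has hulls. Then $(A_0;A_\beta,B)$ has hulls. In particular, if a chain in $\K_\theta$ has good steps, then its endpoints form a good pair.
\end{lem}
\begin{proof}
We may assume $A_\beta B\subseteq Z$. We build a chain of admissible $C_i\supseteq A_iB$, of cardinality $\|A_i\|+\|B\|$, with $C_0=B$ and $C_i\ind{A_iB}Z$. Given $C_i$, from $B\ind{A_i}A_\beta$ we get $C_i\ind{A_i}A_{i+1}$. So there is $C_{i+1}\supseteq A_{i+1}C_i$ with $C_{i+1}\ind{A_{i+1}C_i}Z$. As $C_i\ind{A_{i+1}B}Z$, also $C_{i+1}\ind{A_{i+1}B}Z$. Finite character takes care of limit stages.
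\end{proof}

\begin{lem}\label{mixed} \
\begin{enumerate}
\item Suppose that for every pair $(M,A)$ of admissible models in $\K_\theta$ there is $A'\ge A$ with $(M,A')$ good. Then $\Hull(\theta)$ holds.
\item Let $(M;A,B)$ be an independent triple of admissible models. If $\Hull(\theta)$ holds for $\theta=\|M\|$ and whenever $\|M\|\le\theta<\|A\|+\|B\|$, then the triple has hulls.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $(M;A,B)$ be an independent triple of admissible models of cardinality $\theta$ in $\Mon$, and let $Z$ be small. Apply the hypothesis to an admissible $A^+\le\Mon$ which is final over $A$. The resulting $A'$ embeds into $A^+$ over $A$, so we may assume $A\le A'\le\Mon$. Move $A'$ over $A$ so that $A'\ind{A}BZ$. Then $A'\ind{M}B$, so there is an admissible $C\supseteq A'B$ in $\K_\theta$ with $C\ind{A'B}Z$. Hence $C\ind{AB}Z$.

(2) If $\|M\|<\|A\|$, write $A$ as the union of a chain $\seq{A_i:i<\|A\|}$ of admissible models with $A_0=M$ and $\|A_i\|=\|M\|+|i|$. Lemma \ref{compose} then settles the case $\|B\|=\|M\|$, and by symmetry the case $\|A\|=\|M\|$. If $\|M\|<\|A\|\le\|B\|$, use Lemma \ref{compose} again: its hypothesis is an instance of the case just settled.
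\end{proof}

To find good pairs we first show that, one cardinal higher, a single element creates only finitely much dependence.

\begin{lem}[Finiteness]\label{finite}
Suppose that the chart belongs to a geometry, $\kappa>\lambda$, and $\K_\kappa$ has a one-dimensional pair. Let $L\le\Mon$ be in $\K_\kappa$ and let $y\in\Mon$. Then for every $Z\subseteq\Mon$ with $|Z|\le\kappa$ there are $H\le\Mon$ in $\K_\kappa$ and a finite $Z_0\subseteq Z$ such that $Ly\subseteq H$ and $H\ind{LZ_0}Z$.
\end{lem}
\begin{proof}
Say that $y$ is \emph{finite over $L$} if the conclusion holds. This is preserved by elementary maps.

Build in $\Mon$ chains $\seq{L_\gamma:\gamma<\kappa^+}$ in $\K_\kappa$ and $\seq{L'_\gamma:\gamma<\kappa^+}$ in $\K_{\kappa^+}$ such that $L_0=L$, $L_\gamma\le L'_\gamma$, $\dim(L_{\gamma+1}/L_\gamma)=1$, and $L_{\gamma+1}\ind{L_\gamma}L'_\gamma$. The model $L_{\gamma+1}$ exists by Lemmas \ref{final}(2) and \ref{ext}. By induction on $\alpha\ge\gamma$ we have $L_\alpha\ind{L_\gamma}L'_\gamma$. By saturation we may assume that $y\in\bigcup_\gamma L_\gamma$. So there is a least $\alpha$ such that $y$ is finite over $L_\alpha$. We show that $\alpha=0$.

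Suppose $\alpha=\gamma+1$. For any $Z$ we have $L_\alpha\ind{L_\gamma Z_0}Z$ for all sufficiently big finite $Z_0\subseteq Z$, because $\dim(L_\alpha/L_\gamma)$ is finite. By transitivity, $y$ is finite over $L_\gamma$, a contradiction.

Suppose $\alpha$ is a limit. By saturation there is $y'\in L'_\alpha$ with $y'\equiv_{L_\alpha}y$. Then $y'\in L'_\gamma$ for some $\gamma<\alpha$. Carrying a submodel of $L'_\gamma$ back over $L_\alpha$, we get $H_0\in\K_\kappa$ with $L_\gamma y\subseteq H_0$ and $H_0\ind{L_\gamma}L_\alpha$. Given $Z$, move $L_\alpha$ over $H_0$ to a model $L^*$ with $L^*\ind{H_0}Z$. Then $L^*\ind{L_\gamma}Z$, and $y$ is finite over $L^*$. Take $H\supseteq L^*y$ and a finite $Z_0\subseteq Z$ with $H\ind{L^*Z_0}Z$. Then $H\ind{L_\gamma Z_0}Z$. So again $y$ is finite over $L_\gamma$.
\end{proof}

\begin{lem}\label{good-exists}
Suppose that the chart belongs to a geometry and that $\K_{\theta^+}$ has a one-dimensional pair. If $\theta>\lambda$, there is a good pair $(M,A)$ in $\K_\theta$ with $\dim(A/M)=\theta$. The same holds if $\theta=\lambda$ and $\K_\lambda$ has amalgamation. In that case $M$ and $A$ can be taken to be $\sigma$-limits over $M_*$, for any given infinite regular $\sigma\le\lambda$.
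\end{lem}
\begin{proof}
Suppose that a pair $(M,A)$ in $\K_\theta$ is not good, as shown by $\Mon$, $B$ and $Z$. Take admissible $F_0\le F\le\Mon$ in $\K_\theta$ with $AB\subseteq F_0$ and $F$ final over $F_0$. Then no large extension of $F$ contains an admissible $C\supseteq AB$ in $\K_\theta$ with $C\ind{AB}F$. Indeed, we could carry such a $C$ into $\Mon$ over $F_0$, and then move it over $F_0$ to get $C\ind{AB}Z$. Call $(B,F)$ an \emph{obstruction} for $(M,A)$.

Build chains $\seq{M_\alpha:\alpha<\theta^+}$ and $\seq{N_\alpha:\alpha<\theta^+}$ of admissible models in $\K_\theta$, with $M_\alpha\le N_\alpha$, $\dim(N_0/M_0)=\theta$, and $N_\alpha\ind{M_\alpha}M_{\alpha+1}$, as follows. (The first pair exists because, by Lemma \ref{final}(2), a large model has points outside any submodel of cardinality $\theta^+$.) If $\alpha$ is a limit and $(M_\alpha,N_\alpha)$ is not good, let $(M_{\alpha+1},N_{\alpha+1})$ be an obstruction for it. Otherwise use Remark \ref{tacit} to make $M_{\alpha+1}$ final over $M_\alpha$ and $N_{\alpha+1}$ final over $N_\alpha$. All these pairs have dimension $\theta$. It suffices to show that $(M_\delta,N_\delta)$ is good for club many $\delta$, since we can then choose $\delta$ of cofinality $\sigma$.

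Let $M\le N$ be the unions, let $\Mon\ge N$, and enumerate $N=\{y_i:i<\theta^+\}$. By Lemma \ref{finite} there are a chain $\seq{H_i:i<\theta^+}$ of submodels of $\Mon$ of cardinality $\theta^+$ and finite sets $Z_i\subseteq N$ such that $H_0=M$, $y_i\in H_{i+1}$ and $H_{i+1}\ind{H_iZ_i}N$. For club many limit $\delta$ we have $N_\delta=\{y_i:i<\delta\}\supseteq\bigcup_{i<\delta}Z_i$. For such $\delta$, induction on $i\le\delta$ gives $H_i\ind{MN_\delta}N$. Also $M\ind{M_{\delta+1}}N_{\delta+1}$ by construction. Therefore
$$H_\delta\ind{M_{\delta+1}N_\delta}N_{\delta+1}.$$
Any admissible $C\le H_\delta$ in $\K_\theta$ containing $M_{\delta+1}N_\delta$ now shows that $(M_{\delta+1},N_{\delta+1})$ is not an obstruction. So $(M_\delta,N_\delta)$ is good.
\end{proof}

\begin{thm}\label{hull-thm}
If the chart belongs to a geometry, $\theta>\lambda$, and $\K_{\theta^+}$ has a one-dimensional pair, then $\Hull(\theta)$ holds.
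\end{thm}
\begin{proof}
In the definition of having hulls we may take $Z$ to be a model containing $AB$. So goodness of a pair in $\K_\theta$ does not depend on the chart, and is preserved by all isomorphisms. By Lemma \ref{good-exists} there is a proper good pair. Now apply Lemmas \ref{two-chains}(1), \ref{compose} and \ref{mixed}(1).
\end{proof}

\section{Amalgamation from a geometry}

In this section we assume that $\K$ has a geometry with one-dimensional pairs in every $\kappa>\lambda$. We fix one of its charts and a cardinal $\theta>\lambda$. By Theorem \ref{hull-thm} and Lemma \ref{mixed}(2), every independent triple of models of cardinality greater than $\lambda$ has hulls.

\begin{defin}
Let $\ba,\ba'$ enumerate models $N,N'\le\Mon$ which extend $M$, all in $\K_\theta$. We call $\ba$ and $\ba'$ \emph{parallel over $M$} if $N\ind{M}N'$ and $\ba\equiv_B\ba'$ for every $B\in\K_\theta$ with $M\le B\le\Mon$ and $B\ind{M}NN'$.
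\end{defin}

Parallelism is preserved by elementary maps defined on $NN'$.

\begin{lem}\label{parallel-exists}
If $M\le N\le\Mon$, $(M,N)$ is a pair in $\K_\theta$, and $\ba$ enumerates $N$, then some $\ba'$ in $\Mon$ is parallel to $\ba$ over $M$.
\end{lem}
\begin{proof}
Let $\nu=\theta^{++}$. All models below are submodels of $\Mon$.

\underline{Claim}: There is $S\in\K_\nu$, with $M\le S$ and $S\ind{M}N$, such that whenever $S\le S'\in\K_\nu$, $S'\ind{M}N$, and $\bb\equiv_S\bb'$ are $\theta$-tuples from $S'$, we have $\bb\equiv_N\bb'$.

\underline{Proof of Claim}: Suppose not. Starting from Remark \ref{tacit}, build a chain $\seq{S_\alpha:\alpha<\theta^+}$ in $\K_\nu$ with $S_\alpha\ind{M}N$, and $\theta$-tuples $\bb_\alpha\equiv_{S_\alpha}\bb'_\alpha$ in $S_{\alpha+1}$ with $\bb_\alpha\not\equiv_N\bb'_\alpha$. Together these tuples form a set $W$ of cardinality at most $\theta^+<\nu$. By saturation, $\bigcup_\alpha S_\alpha$ contains some $\ba^*\equiv_W\ba$, and $\ba^*$ lies in some $S_\alpha$. Then $\bb_\alpha\equiv_{\ba^*}\bb'_\alpha$, so $\bb_\alpha\equiv_{\ba}\bb'_\alpha$, a contradiction. $\dagger_{\text{Claim}}$

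Take $T$ final over $S$ with $T\ind{S}N$, so that $T\ind{M}N$. Take $\ba'\equiv_T\ba$, enumerating $N'$, with $N'\ind{T}N$. Then $N\ind{M}N'$ and $NN'\ind{M}T$, and the Claim holds with the same $S$ for $N'$.

Let $B\in\K_\theta$ extend $M$, with $B\ind{M}NN'$. Since $(M;N,N')$ has hulls, there is $F\supseteq NN'$ in $\K_\theta$ with $F\ind{M}B$. Moving $B$ over $F$ does not affect whether $\ba\equiv_B\ba'$, so we may assume $B\ind{M}FT$. Then $BT\ind{M}NN'$. Since $(M;T,B)$ has hulls, there is $S'\supseteq BT$ in $\K_\nu$ with $S'\ind{M}NN'$. Let $\bb$ enumerate $B$. As $T$ is final over $S$, it contains some $\bb'\equiv_S\bb$. Using the Claim for $N$, the choice of $\ba'$, and the Claim for $N'$, we get $\ba\bb\equiv\ba\bb'\equiv\ba'\bb'\equiv\ba'\bb$.
\end{proof}

\begin{lem}\label{parallel-unique}
Let $M\le B\le\Mon$, with $M,B\in\K_\theta$. Suppose that $\ba_1$ and $\ba_2$ are both parallel over $M$ to a tuple $\ba'$ from $B$, and that $\ba_\ell\ind{M}B$ for $\ell=1,2$. Then $\ba_1\equiv_B\ba_2$.
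\end{lem}
\begin{proof}
Move $\ba_2$ over $B$ so that $\ba_2\ind{B}\ba_1$. Then $\ba_1\ind{M}\ba_2$ and $\ba_1\ba_2\ind{M}B$. Using hulls, find $F\supseteq\ba_1\ba_2$ in $\K_\theta$ with $F\ind{M}B$. Move $B$ over $F$ to a model $B'$ with $B'\ind{F}B$. Then $B'\ind{M}FB$, so $\ba_1\equiv_{B'}\ba'\equiv_{B'}\ba_2$. Moving $B'$ back over $F$ gives $\ba_1\equiv_B\ba_2$.
\end{proof}

\begin{thm}\label{ap-thm}
If $\K$ has a geometry with one-dimensional pairs in every $\kappa>\lambda$, then $\K_\theta$ has amalgamation for every small $\theta>\lambda$.
\end{thm}
\begin{proof}
We first find a proper pair $(M,N)$ in $\K_\theta$ such that $N$ embeds over $M$ into \emph{every} large extension of $M$.

Work in some $\Mon$ and start with a one-dimensional pair $(M_0,N_0)$ in $\K_\theta$. Given $(M_n,N_n)$, let $\ba_n$ enumerate $N_n$, and let $\ba'_n$, enumerating $N'_n$, be parallel to $\ba_n$ over $M_n$. Choose $M_{n+1}$ final over $N'_n$ and independent from $N_n$ over $N'_n$. Then $N_n\ind{M_n}M_{n+1}$. Let $N_{n+1}\in\K_\theta$ contain $N_nM_{n+1}$. Put $M=\bigcup_nM_n$ and $N=\bigcup_nN_n$. We have $N_n\ind{M_n}M$ for all $n$, and in particular $M\ne N$.

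Let $\Mon'\ge M$. By Lemma \ref{elem}(1), each $\id_{M_n}$ is elementary from $\Mon$ to $\Mon'$. We construct an increasing sequence of elementary maps $f_n:N_nM_{n+1}\to\Mon'$ over $M_{n+1}$ such that $f_n[N_n]\ind{M_n}M$. To get $f_0$, extend $\id_{M_1}$ and move the image over $M_1$.

Given $f_n$, let $h:N_{n+2}\to\Mon'$ be an elementary extension of $\id_{M_{n+2}}$. Both $h(\ba_n)$ and $f_n(\ba_n)$ are parallel to $\ba'_n$ and independent from $M_{n+2}$ over $M_n$. By Lemma \ref{parallel-unique}, $h(\ba_n)\equiv_{M_{n+2}}f_n(\ba_n)$. So we may assume that $h$ extends $f_n$. The triple $(M_n;f_n[N_n],M_{n+2})$ has hulls and $f_n[N_n]\ind{M_{n+2}}M$. Hence there is $F\supseteq f_n[N_n]M_{n+2}$ in $\K_\theta$ with $F\ind{M_{n+2}}M$. After moving the image of $h$ over $F$, we have $h[N_{n+1}]\ind{M_{n+2}}M$. Since also $h[N_{n+1}]\ind{M_{n+1}}M_{n+2}$, the restriction of $h$ serves as $f_{n+1}$. The union of the $f_n$ embeds $N$ into $\Mon'$ over $M$.

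Now take a chain $\seq{L_\alpha:\alpha<\theta^+}$ with $L_0=M$ and all steps isomorphic to $(M,N)$. By Lemma \ref{final}(1), some $L_\alpha$ contains a final extension $L$ of $M$. Step by step, $L_\alpha$ embeds over $M$ into every large extension of $M$. By Lemma \ref{elem}(1) applied to the copies of $L$, the map $\id_M$ is elementary between any two large extensions of $M$. Thus $M$ is an amalgamation base in $\K_\theta$, and categoricity in $\theta$ finishes the proof.
\end{proof}

\section{A geometry from amalgamation}\label{geom-sec}

From now until Theorem \ref{main-thm} we assume that $\K_\lambda$ has amalgamation. We use Lemma \ref{elem}(4) freely.

\subsection{Minimal types}

By categoricity, every $M\in\K_\lambda$ is an $\omega$-limit over some submodel. Lemma \ref{ext}, for the trivial chart based on that submodel, shows that an element outside $M$ has conjugates over $M$ outside any small set. In particular nonalgebraic types have nonalgebraic extensions. A nonalgebraic type over $M\in\K_\lambda$ is \emph{minimal} if it has only one nonalgebraic extension to each $M'\ge M$ in $\K_\lambda$. This extension is again minimal.

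\begin{lem}\label{minimal} \
\begin{enumerate}
\item There is a minimal type.
\item If $p$ is a minimal type over $L$ and $L\le M<N$, with $M,N$ of any cardinality, then $p$ is realized in $N\setminus M$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) This is standard. There are at most $\lambda$ types over a model in $\K_\lambda$, since it has a universal extension. Suppose no type is minimal, and let $\chi$ be least with $2^\chi>\lambda$. Build pairs $(M_\eta,N_\eta)$ in $\K_\lambda$ for $\eta\in{}^{\le\chi}2$, increasing and continuous along branches, with a fixed element $a\in N_\eta\setminus M_\eta$. Require that $M_{\eta0}=M_{\eta1}$ and that $a$ has different types over this model in $N_{\eta0}$ and $N_{\eta1}$. As $2^{<\chi}\le\lambda$, there are embeddings of the $M_\eta$ into a single model in $\K_\lambda$ which increase along branches and are equal for $\eta0$ and $\eta1$. The branches give $2^\chi$ types over that model, a contradiction.

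(2) By the L\"owenheim--Skolem axiom, and extending $p$, we may assume $M=L$ and $N\in\K_\lambda$. Identify $M$ with $E(I\times\omega)$ and realize $p$ by $z\in E(I\times\lambda^+)$. By \eqref{absorb}, for some $n$ there is an order embedding $e$ which fixes a support of $z$ and maps $I\times\omega$ into $I\times n$. The type of $z$ over $\hat e[M]$ is minimal, so its type over $M^-=E(I\times n)$ is minimal. Thus every minimal type has a minimal restriction to a submodel over which its domain is an $\omega$-limit.

Let $p'$ be the nonalgebraic extension of $p$ to some $M'\in\K_\lambda$, and let $p''$ be its nonalgebraic extension to an $\omega$-limit $M''$ over $M'$. An isomorphism $M\cong M''$ over $M^-$ takes $p$ to $p''$. Likewise $(M',p')\cong(M'',p'')$. So $(M,p)\cong(M',p')$. If $N$ omitted $p$, we could therefore stack $\lambda^+$ copies of $(M,N)$ to get a model in $\K_{\lambda^+}$ omitting $p$, contrary to saturation.
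\end{proof}

For $A\subseteq\Mon$ with $|A|\le\lambda$, let $\acl(A)$ be the intersection of all submodels of $\Mon$ of cardinality $\lambda$ containing $A$. This is a closure operator, and it is preserved by elementary maps.

\begin{lem}\label{exchange}
Let $|A|\le\lambda$, and let $y,z$ realize minimal types $q,p$ whose domains are contained in $A$.
\begin{enumerate}
\item All realizations of $p$ outside $\acl(A)$ are conjugate over $A$.
\item If $y\in\acl(Az)\setminus\acl(A)$, then $z\in\acl(Ay)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Suppose $z_\ell\notin M_\ell\supseteq A$ for $\ell=1,2$. A realization of $p$ outside $M_1M_2$ is conjugate to $z_\ell$ over $M_\ell$ for both $\ell$.

(2) Suppose not. Take $\lambda^+$ distinct conjugates $y_i$ of $y$ over $A$, and a realization $z'$ of $p$ outside a small model containing $A$ and all the $y_i$. By (1), $y_iz'\equiv_Ayz$. So all the $y_i$ lie in $\acl(Az')$, which has cardinality at most $\lambda$.
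\end{proof}

Fix a minimal type $p$ over $M_*$. For $N\ge M_*$ let $P(N)$ be the set of realizations of $p$ in $N$. Let $\cl(W)$ consist of the points lying in $\acl(M_*W_0)$ for some finite $W_0\subseteq W$. By amalgamation in $\lambda$, this may be computed in any large extension of any submodel of $N$ of cardinality $\lambda$ containing $M_*W_0$. By Lemma \ref{exchange} it defines a chart, \emph{the chart of $p$}, which is the chart we use from now on. By Lemma \ref{minimal}(2),
\begin{equation}\label{novp}
\text{if $M_*\le M\le N$ and $P(M)=P(N)$, then $M=N$.}
\end{equation}

\subsection{Dependence over a model}

Call a finite tuple $\bz$ \emph{generic over $A$} if $z_k\notin\acl(Az_0\ldots z_{k-1})$ for all $k$. For points, and $A\supseteq M_*$, this is independence in a pregeometry. A family of points is then called generic if all its finite subfamilies are. We must show that dependence over a model is already visible over its points.

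\begin{lem}\label{dom}
For every $L\ge M_*$ in $\K_\lambda$ there are $L\le M\le H$ in $\K_\lambda$ and a point $z\in H\setminus M$ such that every finite tuple of points which is generic over $Mz$ is generic over $H$.
\end{lem}
\begin{proof}
Suppose not. Fix a point $z\notin L$ and build chains $L\le M_\alpha\le H_\alpha$ in $\K_\lambda$, for $\alpha<\lambda^+$, with $z\in H_\alpha\setminus M_\alpha$. At stage $\alpha$ choose $\bz_\alpha$ generic over $M_\alpha z$ but not over $H_\alpha$. By exchange $z\notin\acl(M_\alpha\bz_\alpha)$, so we can put $\bz_\alpha$ into $M_{\alpha+1}$. The unions form a pair $(M,H)$ in $\K_{\lambda^+}$.

By Lemma \ref{two-chains}(2) with $\sigma=\omega$, and \eqref{absorb}, there are embeddings $e_n:H\to M$ for $n<\omega$, not necessarily over $M_*$, such that each finite subset of $M$ is fixed pointwise by one of them. Take $\alpha$ with $e_n[H_\alpha]\subseteq M_\alpha$ for all $n$, and take $n$ such that $e_n$ fixes $\bz_\alpha$. Being generic over $M_\alpha$, the tuple $\bz_\alpha$ is generic over $e_n[H_\alpha]$. So it is generic over $H_\alpha$, a contradiction.
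\end{proof}

\begin{lem}\label{fin}
Let $M_*\le A\le M$ with $\|A\|=\lambda<\|M\|$. A finite tuple $\bz$ of points which is independent over $P(M)$ is generic over $A$.
\end{lem}
\begin{proof}
We may assume $\|M\|=\lambda^+$. By saturation choose $\bz_i$ in $M$, for $i<\lambda^+$, conjugate to $\bz$ over $A\cup\bigcup_{j<i}\bz_j$. Together these tuples are generic over $M_*$. View $M$ as $E(\lambda^+)$ and thin out the sequence by the $\Delta$-system lemma. We may then assume that over each subset of $M$ of cardinality $\lambda$, some tail of the sequence is indiscernible, meaning that its increasing $n$-tuples are conjugate for each $n$.

Call $L\in\K_\lambda$ \emph{harmless} if $M_*\le L\le M$ and some $\lambda^+$ of the $\bz_i$ are together generic over $L$. Equivalently, a tail of the sequence is generic over $L$. The model $M_*$ is harmless. It suffices to put $A$ inside a harmless model, for then some $\bz_i$, and hence $\bz$, is generic over $A$.

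(a) \emph{A harmless $L$ has a harmless universal extension.} Identify $M$ with $E(I\times\lambda^+)$ so that $L=E(I_0)$, where $I_0,I_1$ are the first two copies of $I$. For $\lambda^+$ many $i$ in a tail which is generic over $L$, the support of $\bz_i$ meets $I_1$ in the same finite set. Let $J$ be a nonempty initial segment of $I_1$ below this set. By \eqref{absorb}, $L'=E(I_0+J)$ is universal over $L$. Any finitely many of these $\bz_i$ are fixed by some $\hat e$ which maps $L'$ into $L$. So they are together generic over $L'$.

(b) \emph{If $L$ is harmless and $w\in P(M)$, some harmless model contains $Lw$.} Let $L'\le H$ and $z$ be given by Lemma \ref{dom} for $L$. By (a) we may assume that $L'$ is harmless. If $w\notin L'$, then by minimality we may further assume $z=w$ and $H\le M$. A tail of the sequence is generic over $L'$. By exchange a shorter tail is generic over $L'w$, and hence over $H$.

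(c) \emph{If a chain of harmless models has limit length less than $\lambda^+$ and cofinally many universal steps, then its union $L$ is harmless.} Some tail is generic over all members of the chain. By Fact \ref{limit} and \eqref{absorb}, any finite part of this tail is fixed by some $\hat e$ which maps $L$ into a member of the chain. So the tail is generic over $L$.

By (a)--(c) there is a chain of harmless models of length $\lambda^+$ whose union contains $P(M)$. By \eqref{novp} the union is $M$. So some member contains $A$.
\end{proof}

The next lemma is a version of the density of reduced triples.

\begin{lem}\label{reduce}
Let $(M,N)$ be a pair of submodels of $\Mon$ in $\K_\kappa$, let $z\in N\setminus M$, and let $\kappa'\in\{\kappa,\kappa^+\}$. There is a pair $(M',N')$ of submodels of $\Mon$ in $\K_{\kappa'}$, with $M\le M'$, $N\le N'$ and $z\notin M'$, such that for each $x\in N'\setminus M'$ there is $M_x\in\K_\kappa$ with $M\le M_x\le M'$ for which every submodel of $\Mon$ containing $M_xx$ contains $z$.
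\end{lem}
\begin{proof}
Build a chain of pairs in $\K_\kappa$, of length $\kappa\cdot\omega$ or $\kappa^+$, whose lower models are strictly increasing and omit $z$. This is possible by Lemma \ref{ext} for a trivial chart. By bookkeeping, consider each element $x$ of each upper model at some stage, and add it to the lower model if this can be done while omitting $z$.
\end{proof}

\begin{lem}\label{geometry}
The charts of the minimal types form a geometry, and $\K_{\lambda^+}$ has a one-dimensional pair of models extending $M_*$.
\end{lem}
\begin{proof}
Let $p,q$ be minimal types whose domains lie in a small $M$ with $\|M\|>\lambda$. Take $L\le M$ in $\K_\lambda$ containing both domains and a realization $z\notin L$ of $p$. Lemma \ref{reduce} with $\kappa'=\lambda$ and Lemma \ref{minimal}(2) give $L'\ge L$ in $\K_\lambda$ and a realization $y$ of $q$ such that $y,z\notin L'$ and $z\in\acl(L'y)$. By exchange $\acl(L'y)=\acl(L'z)$. We may assume $L'\le M$. By minimality, every realization of $p$ outside $L'$ is then interalgebraic over $L'$ with a realization of $q$, and conversely. Corresponding elements lie in the same extensions of $M$. Corresponding tuples are generic over the same supersets of $L'$, so by Lemma \ref{fin} one is independent over $M$ exactly when the other is. Hence the two charts agree over $M$.

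Now apply Lemma \ref{reduce} to $M_*$ and a point $z$, with $\kappa'=\lambda^+$. Each point $x\in N'\setminus M'$ satisfies $z\in\acl(M_xx)$, so $x,z$ are dependent over $P(M')$ by Lemma \ref{fin}. Thus $\dim(N'/M')=1$.
\end{proof}

\subsection{One-dimensional pairs in all small cardinals}

We write $\Sep(\kappa)$ for the following statement: for every admissible $L\le\Mon$ in $\K_\kappa$, every point $z$ and every small $Z$, there is an admissible $H\le\Mon$ in $\K_\kappa$ with $Lz\subseteq H$ and $H\ind{Lz}Z$.

\begin{lem}\label{sep-base}
$\Sep(\lambda)$ holds.
\end{lem}
\begin{proof}
We may assume $z\notin L$. Let $(M,N)$ be the pair from Lemma \ref{geometry} and let $w\in N\setminus M$ be a point. Choose a copy $L_1\le M$ of $L$ over $M_*$ and an admissible $H_1\le N$ in $\K_\lambda$ containing $L_1w$. Choose $M_1\in\K_\lambda$ with $L_1\le M_1\le M$ and $P(H_1)\subseteq\cl(M_1w)$. By Lemma \ref{ext}, the isomorphism $L_1\cong L$ extends to $f:M_1\to\Mon$ with $f[M_1]\ind{L}Zz$. In particular $z\notin f[M_1]$. By minimality, $f$ has an elementary extension to $M_1H_1$ sending $w$ to $z$. The image of $H_1$ is as required.
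\end{proof}

\begin{lem}\label{sequences}
Suppose that $\K_\kappa$ has amalgamation, that $\Sep(\kappa)$ holds, and that $p$ has only one nonalgebraic extension to each $M\ge M_*$ in $\K_\kappa$.
\begin{enumerate}
\item Two sequences of points of the same length $\alpha\le\kappa$, each independent over an admissible $M\in\K_\kappa$, are conjugate over $M$.
\item If $\seq{L_n:n<\omega}$ is a chain of admissible models in $\K_\kappa$ with $\dim(L_{n+1}/L_n)=\kappa$ for all $n$, then its union is universal over $L_0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Call the sequences $\seq{z_i}$ and $\seq{z'_i}$. We build a chain of admissible $L_i\in\K_\kappa$ and increasing embeddings $f_i:L_i\to\Mon$, for $i\le\alpha$, starting from $\id_M$. We require that $z_j\in L_i$ and $f_i(z_j)=z'_j$ for $j<i$, and that $\seq{z_j:j\ge i}$ and $\seq{z'_j:j\ge i}$ are independent over $L_i$ and $f_i[L_i]$ respectively. At limits take unions. Given $f_i$, the hypotheses let us extend it to an elementary $g$, with domain of cardinality $\kappa$, such that $g(z_i)=z'_i$ and all the $z'_j$ are in the range of $g$. By $\Sep(\kappa)$ choose $L_{i+1}\supseteq L_iz_i$ independent over $L_iz_i$ from $\{z_j,g^{-1}(z'_j):j<\alpha\}$. Extend $g$ to $L_{i+1}$ and let $f_{i+1}$ be its restriction to $L_{i+1}$. The map $f_\alpha$ is elementary by amalgamation.

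(2) Let $L_0\le N_0\le\Mon$ with $N_0\in\K_\kappa$. We build increasing embeddings $f_n:L_n\to\Mon$, with $f_0$ the identity, and a chain of $N_n\le\Mon$ in $\K_\kappa$, such that $f_n[L_n]\le N_n$ and $P(N_n)\subseteq f_{n+1}[L_{n+1}]$. To get $f_{n+1}$, use (1) to map part of a basis of $L_{n+1}$ over $L_n$ onto a basis of $N_n$ over $f_n[L_n]$. By \eqref{novp}, $\bigcup_nf_n$ maps onto $\bigcup_nN_n$. Its inverse embeds $N_0$ into $\bigcup_nL_n$ over $L_0$.
\end{proof}

\begin{thm}\label{geometry-thm}
For every small $\kappa\ge\lambda$, the statements $\Sep(\kappa)$ and $\Hull(\kappa)$ hold, $\K_{\kappa^+}$ has a one-dimensional pair, and $\K_\kappa$ has amalgamation.
\end{thm}
\begin{proof}
We prove the first three assertions by induction on $\kappa$. The last then follows from Theorem \ref{ap-thm}.

For $\kappa=\lambda$, only $\Hull(\lambda)$ is left to show. Let $M$ be a $\sigma$-limit over $M_*$. By Lemma \ref{good-exists} and Fact \ref{limit} there is a chain $\seq{L_n:n<\omega}$ of $\sigma$-limits over $M_*$, with $L_0=M$, whose steps are good and of dimension $\lambda$. Its union $L$ is universal over $M$ by Lemma \ref{sequences}(2), and $(M,L)$ is good by Lemma \ref{compose}. Now apply Lemma \ref{mixed}(1).

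Let $\kappa>\lambda$, and let $L,z,Z$ be as in $\Sep(\kappa)$, with $z\notin L$. Take an admissible $L_0\le L$ in $\K_\lambda$. By $\Sep(\lambda)$ there is an admissible $B\supseteq L_0z$ in $\K_\lambda$ with $B\ind{L_0z}LZ$. Then $(L_0;L,B)$ is an independent triple, and it has hulls by Lemma \ref{mixed}(2) and the induction hypothesis. If $H\supseteq LB$ and $H\ind{LB}Z$, then $H\ind{Lz}Z$. This proves $\Sep(\kappa)$.

It follows that, when $M_*\le M$ and $z$ is a point, the pairs $(M',N')$ given by Lemma \ref{reduce} for this $\kappa$ are one-dimensional. Indeed, if $x\in N'\setminus M'$ is a point, then $z\in\cl(M_xx)$, since otherwise $\Sep(\kappa)$ would give a model containing $M_xx$ but not $z$. So $\K_{\kappa^+}$ has a one-dimensional pair, and Theorem \ref{hull-thm} gives $\Hull(\kappa)$.
\end{proof}

\section{Uniqueness of extensions}

We keep the assumptions and the chart of Section \ref{geom-sec}. We now have amalgamation in all small cardinals. Hence all embeddings of small submodels of $\Mon$ are elementary. Moreover, by going up along a chain, an embedding of $M$ into a small model $M'$ extends to any $N\ge M$ with $\|N\|<\|M'\|$.

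\begin{lem}\label{generic}
The type $p$ has only one nonalgebraic extension to each small $M\ge M_*$. Thus Lemma \ref{sequences} applies in every small cardinal.
\end{lem}
\begin{proof}
Let $\|M\|=\theta>\lambda$ and let $z,z'\in\Mon\setminus M$ be points. Comparing both with a third point, we may assume that they are independent over $M$. Take an admissible $M_0\le M$ in $\K_\lambda$. Two applications of $\Sep(\lambda)$ give an admissible $H\supseteq M_0zz'$ in $\K_\lambda$ with $H\ind{M_0}M$.

Take any proper pair $(M_1,N)$ in $\K_\theta$ with $M_0\le M_1\le N\le\Mon$, and a copy $N'$ of $N$ which is parallel to it over $M_1$. Let $w\in N\setminus M_1$ be a point and let $w'$ be its counterpart in $N'$. By Lemma \ref{sequences}(1) in $\lambda$, we have $ww'\equiv_{M_0}zz'$. So, after applying an embedding over $M_0$ of a model containing $NN'$, we may assume $w=z$ and $w'=z'$.

By Remark \ref{tacit} there is $H'\ge H$ in $\K_{\theta^+}$ with $H'\ind{H}NN'$. A model in $\K_\theta$ containing $MH$ embeds into $H'$ over $H$. This embedding fixes $z$ and $z'$, so we may replace $M$ by its image. Then $M\ind{M_0}NN'$. The triple $(M_0;M,M_1)$ has hulls by Lemma \ref{mixed}(2). So there is $B\supseteq MM_1$ in $\K_\theta$ with $B\ind{M_1}NN'$. By parallelism, $z\equiv_Bz'$.
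\end{proof}

\begin{lem}\label{internal}
Let $(M,N)$ be a pair in $\K_\kappa$, $\kappa\ge\lambda^{++}$, and let $Y\subseteq P(N)$ be independent over $M$, with $|Y|=\kappa$. There is $N'$ with $M\le N'\le N$ such that $Y$ is a basis of $N'$ over $M$.
\end{lem}
\begin{proof}
Write $\kappa=\theta^+$ and $Y=\{y_\alpha:\alpha<\kappa\}$. Let $M$ be the union of a chain $\seq{M_\alpha:\alpha<\kappa}$ in $\K_\theta$. We build a chain of models $H_\alpha\in\K_\theta$ with $M_\alpha\le H_\alpha\le N$, starting with $H_0=M_0$, such that $y_\alpha\in H_{\alpha+1}$ and $Y\cap H_\alpha$ is a basis of $H_\alpha$ over $M_\alpha$. Its union will be $N'$.

Given $H_\alpha$, note that $H_\alpha\ind{M_\alpha}M_{\alpha+1}$. Let $S=H_\alpha M_{\alpha+1}y_\alpha$ and take $F\le N$ in $\K_\theta$ containing $S$. By $\Hull(\theta)$ and $\Sep(\theta)$, a large extension of $N$ contains a model $C\supseteq S$ in $\K_\theta$ with $C\ind{S}F$. A basis $W$ of $C$ over $S$ is independent over $F$. Since $|Y|>\theta$, there is $W'\subseteq Y$, independent over $F$, with $|W'|=|W|$. By Lemma \ref{sequences}(1) and saturation, some elementary map $FC\to N$ over $F$ takes $W$ onto $W'$. Let $H_{\alpha+1}$ be the image of $C$.
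\end{proof}

For an arbitrary cardinal $\mu\ge\lambda$, let $\Uq(\mu)$ be the following statement. If $(M,N)$ and $(M,N')$ are pairs in $\K_\mu$ of dimension $\mu$, with $M_*\le M$, then every bijection from a basis of $N$ over $M$ onto a basis of $N'$ over $M$ extends to an isomorphism $N\cong N'$ over $M$.

\begin{thm}\label{unique-thm}
$\Uq(\kappa)$ holds for every small $\kappa\ge\lambda^{++}$.
\end{thm}
\begin{proof}
Let $\pi:Y\to Y'$ be the bijection, and split $Y$ into sets $Y_n$ of cardinality $\kappa$, for $n<\omega$. By Lemma \ref{internal} there is a chain $\seq{N_n:n<\omega}$ inside $N$ with $N_0=M$ such that $Y_n$ is a basis of $N_{n+1}$ over $N_n$. By \eqref{novp} its union is $N$. With Lemma \ref{sequences}(2), this shows that every extension of dimension $\kappa$ is universal. Choose $\seq{N'_n:n<\omega}$ in the same way for the sets $\pi[Y_n]$. Then each $N'_{n+1}$ is universal over $N'_n$.

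We build increasing embeddings $f_n:N_n\to N'_{n+1}$, with $f_0=\id_M$, such that $f_{n+1}$ agrees with $\pi$ on $Y_n$. Given $f_n$, the set $\pi[Y_n]\subseteq N'_{n+1}$ is independent over $f_n[N_n]$. By Lemma \ref{sequences}(1), $f_n\cup(\pi\rest Y_n)$ extends to an embedding of $N_{n+1}$ into an extension of $N'_{n+1}$ in $\K_\kappa$. Embed this extension into $N'_{n+2}$ over $N'_{n+1}$ and compose. The union of the $f_n$ is an embedding $N\to N'$ over $M$ which extends $\pi$. It is onto by \eqref{novp}.
\end{proof}

\section{The derived class and the main theorem}\label{main-sec}

Cardinals are no longer assumed to be small. Fix $M_0\in\K_{\lambda^{++}}$ extending $M_*$. If $M_0\le M$ and $\|M\|>\lambda^{++}$, then any basis $X$ of $M$ over $M_0$ has cardinality $\|M\|$, because by \eqref{novp} no proper submodel contains $M_0X$.

\begin{lem}\label{step-up}
Let $\kappa>\lambda^{++}$ and suppose that $\Uq(\mu)$ holds for all $\mu\in[\lambda^{++},\kappa)$. If $M,M'\in\K_\kappa$ extend $M_0$, then every bijection $\pi:X\to X'$ between bases of $M$ and $M'$ over $M_0$ extends to an isomorphism $M\cong M'$ over $M_0$. In particular $\K$ is categorical in $\kappa$.
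\end{lem}
\begin{proof}
By closing off, write $M$ and $M'$ as unions of chains $\seq{M_i:i<\kappa}$ and $\seq{M'_i:i<\kappa}$ which start at $M_0$ and have the following properties. Both $M_i$ and $M'_i$ have cardinality $\lambda^{++}+|i|$. The sets $X\cap M_i$ and $X'\cap M'_i$ are bases of these models over $M_0$ and correspond under $\pi$. Each step adds $\|M_i\|$ elements of $X$. Now build the isomorphism along the chains, using $\Uq(\|M_i\|)$ at successor steps. For the last sentence, note that $\K_\kappa\ne\emptyset$ and that each of its members contains a copy of $M_0$.
\end{proof}

\begin{defin}
The \emph{derived class} $\D$ consists of the three-sorted structures
$$(M,N_1,N_2;\ j_1,j_2,X,f_1,f_2),$$
with constants for the elements of $M_0$, such that:
\begin{enumerate}
\item $M_0\le M$, and $X$ is a basis of $M$ over $M_0$ with $|X|\ge\lambda^{+3}$.
\item $N_\ell\in\K$ and $j_\ell:M\to N_\ell$ is an embedding, for $\ell=1,2$.
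\item $f_\ell$ is a bijection from $X$ onto a basis of $N_\ell$ over $M$, where $M$ is identified with $j_\ell[M]$.
\end{enumerate}
We order $\D$ by substructure together with the ordering of $\K$ on each sort.
\end{defin}

\begin{lem}[Main lemma]\label{derived} \
\begin{enumerate}
\item $\D$ is an AEC with arbitrarily large models and $\LS(\D)\le\lambda^{+3}$.
\item $\D$ is categorical in $\lambda^{+n}$ for $3\le n<\omega$, and has amalgamation in $\lambda^{+4}$.
\item If $\D$ is categorical in a cardinal $\mu\ge\lambda^{+3}$, then $\Uq(\mu)$ holds.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Independence and spanning have finite character. So $\D$ is closed under unions of chains, and the L\"owenheim--Skolem axiom follows by closing off. The other axioms are inherited from $\K$. For $\mu\ge\lambda^{+3}$, a model in $\K_{\mu^+}$ extending $M_0$ has submodels $M_0\le M\le N$ of cardinality $\mu$ with $\dim(N/M)=\mu$. These give a member of $\D_\mu$.

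(2) Let $\kappa\ge\lambda^{+3}$ be small. Given two members of $\D_\kappa$, match their first sorts and their sets $X$ by Lemma \ref{step-up}, and match the other two sorts by $\Uq(\kappa)$. Both steps are justified by Theorem \ref{unique-thm}. So $\D$ satisfies Hypothesis \ref{hyp} with $\lambda^{+3}$ in place of $\lambda$.

Take the elements of $X$ as points and declare every set of points closed. With arbitrary bases, this defines a geometry on $\D$. By Theorem \ref{ap-thm} for $\D$, it remains to find a pair in $\D_\kappa$ which adds exactly one element to $X$.

Recall from the proof of Theorem \ref{geometry-thm} that Lemma \ref{reduce} yields one-dimensional pairs in $\K_\kappa$. Use it to get such a pair $(M,M')$ with $M_0\le M$ and a point $x\in M'\setminus M$. By Lemma \ref{ext}, $M$ has an extension in $\K_\kappa$ of dimension $\kappa$ which omits $x$. A second use of Lemma \ref{reduce} gives a one-dimensional pair $(N,N'')$ in $\K_\kappa$ with $M\le N$, $\dim(N/M)=\kappa$, $M'\le N''$ and $x\notin N$. Let $N'\in\K_\kappa$ be a one-dimensional extension of $N''$, with a new point $y$. If $Y$ is a basis of $N$ over $M$, then $Y\cup\{y\}$ is a basis of $N'$ over $M'$. Choose a basis $X$ of $M$ over $M_0$ and a bijection $X\to Y$, and extend it by $x\mapsto y$. This makes $(M,N,N)$ and $(M',N',N')$ into the required pair.

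(3) Let $(M,N)$, $(M,N')$ and $\pi:Y\to Y'$ be as in $\Uq(\mu)$. Since $M_0$ embeds into $M$ over $M_*$, we may assume $M_0\le M$. Choose a basis $X$ of $M$ over $M_0$ and a bijection $f:X\to Y$. Consider the members $(M,N,N';X,f,\pi f)$ and $(M,N,N;X,f,f)$ of $\D_\mu$, where the $j_\ell$ are inclusions. Let $g_0,g_1,g_2$ be the components of an isomorphism from the first to the second. Then $g_1$ and $g_2$ both extend $g_0$, and $g_1f=fg_0=g_2\pi f$ on $X$. So $g_2^{-1}g_1:N\cong N'$ is over $M$ and extends $\pi$.
\end{proof}

We now drop the standing hypotheses.

\begin{thm}\label{main-thm}
Let $\K$ be an AEC with arbitrarily large models and let $\lambda\ge\LS(\K)$. If $\K$ has amalgamation in $\lambda$ and is categorical in $\lambda^{+n}$ for all $n<\omega$, then $\K$ is categorical in every cardinal $\ge\lambda$.
\end{thm}
\begin{proof}
Fix $\lambda$. Call an AEC \emph{suitable} if, for some $m<\omega$, it satisfies the hypotheses with $\lambda^{+m}$ in place of $\lambda$. We show by induction on $\kappa\ge\lambda^{+\omega}$ that every suitable AEC is categorical in $\kappa$.\footnote{An AEC is determined by its models and embeddings of size at most its L\"owenheim--Skolem number, so this is an induction over sets.}

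Let $\K$ be suitable, as witnessed by $\lambda'=\lambda^{+m}$. Discard the models of cardinality less than $\lambda'$ and apply the preceding results with $\lambda'$ in place of $\lambda$. By Lemma \ref{derived}(1) and (2), the derived class $\D$ is suitable. With the induction hypothesis, it is categorical in every cardinal of $[(\lambda')^{+3},\kappa)$. By Lemma \ref{derived}(3) and Theorem \ref{unique-thm}, $\Uq(\mu)$ holds for all $\mu\in[(\lambda')^{++},\kappa)$. By Lemma \ref{step-up}, $\K$ is categorical in $\kappa$.
\end{proof}

To remove the amalgamation hypothesis we use an instance of the weak diamond which is provable in ZFC. The following is \cite[I.3.8]{shbook} when $\theta=\lambda^+$. For the general case see \cite[1.2.4]{shvi} and the proof of \cite[Corollary 5.8]{vasey}.

\begin{fact}\label{wd}
Let $\K$ be an AEC, let $\lambda\ge\LS(\K)$, and let $\theta$ be least such that $2^\lambda<2^\theta$. If $\K$ is categorical in every cardinal of $[\lambda,\theta]$, then $\K$ has amalgamation in some cardinal of $[\lambda,\theta)$.
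\end{fact}

\begin{cor}\label{main-cor}
Let $\K$ be an AEC with arbitrarily large models and let $\lambda\ge\LS(\K)$. If $\K$ is categorical in every cardinal of $[\lambda,(2^\lambda)^{+\omega})$, then $\K$ is categorical in every cardinal $\ge\lambda$. If $2^\lambda<2^{\lambda^+}$, the interval $[\lambda,\lambda^{+\omega})$ is enough.
\end{cor}
\begin{proof}
Let $\theta$ be least such that $2^\lambda<2^\theta$. Then $\theta\le2^\lambda$, so in both cases $\K$ is categorical throughout $[\lambda,\theta^{+\omega})$. Apply Theorem \ref{main-thm} at the cardinal given by Fact \ref{wd}.
\end{proof}

\end{document}
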